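\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Sym}{\mathrm{Sym}^2}
\newcommand{\e}{\mathbf e}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Twisted symmetric square $L$-functions in the depth aspect]{The exponent $5/9$ for twisted symmetric square $L$-functions in the depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a Hecke cusp form $f$ of level one and an odd prime $q$. For primitive characters $\chi$ modulo $q^\ell$ we show that
$$
L\left(\tfrac12,\Sym f\otimes\chi\right)\ll_{f,q,\eps}q^{\ell\left(\frac59+\eps\right)}.
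$$
The main step is a bound with exponent $5/4$ for the second moment of the twists of a $GL(3)$ $L$-function by the characters modulo a power of $q$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a Hecke cusp form $f$ for $SL_2(\Z)$. For a primitive character $\chi$ modulo $M$, the convexity bound reads
$$
L\left(\tfrac12,\Sym f\otimes\chi\right)\ll_{f,\eps}M^{\frac34+\eps}.
$$
We study the depth aspect, in which $M=q^\ell$ with a fixed prime $q$. Here Munshi \cite{Mu} lowered the exponent to $2/3$ for holomorphic $f$, and Sun and Zhao \cite{SZ} obtained $27/40$ for general $GL(3)$ Maass forms. The best exponent in the literature appears to be $5/8$. It was found by Blomer \cite{Bl} for quadratic characters of prime modulus, and extended to all characters, for Maass forms $f$, by Ganguly, Humphries, Lin and Nunes \cite{GHLN}. They reach $3/5$ when $M$ has a suitable coprime factorization, a condition which excludes prime powers. We prove the following.

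\begin{theorem}\label{main}
Let $f$ be a holomorphic or Maass Hecke cusp form for $SL_2(\Z)$, let $q$ be an odd prime, and let $\chi$ be primitive modulo $q^\ell$. Then
$$
L\left(\tfrac12,\Sym f\otimes\chi\right)\ll_{f,q,\eps}q^{\frac59\ell+\ell\eps}.
$$
\end{theorem}

This rests on a mean value estimate for which self-duality is not needed. A star on a sum over characters restricts it to primitive ones.

\begin{theorem}\label{second}
Let $\pi$ be a cuspidal automorphic representation of $PGL_3(\A_\Q)$, unramified at all primes, and let $Q$ be a power of the odd prime $q$. There is $B=B(\eps)$ such that for all real $t$
$$
\sideset{}{^\star}\sum_{\psi\bmod Q}\left|L\left(\tfrac12+it,\pi\otimes\psi\right)\right|^2\ll_{\pi,q,\eps}Q^{\frac54+\eps}(1+|t|)^B.
$$
\end{theorem}

\begin{remark}
Orthogonality of characters gives the exponent $3/2$ in Theorem~\ref{second}. In the $t$-aspect, Dasgupta, Leung and Young \cite{DLY} obtained $4/3$ for the second moment, and deduced the subconvex exponent $4/7$ by the method of Lin, Nunes and Qi \cite{LNQ}. The Eisenstein analogue of Theorem~\ref{second} is the sixth moment of Dirichlet $L$-functions. There $5/4$ follows from \cite{MW} and is slightly improved in \cite{MZ}, by arguments that use the factorization of the $L$-function.
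\end{remark}

\begin{remark}
We do not reach the Weyl exponent $1/2$. By Lemma~\ref{recip} below, an exponent $1+\delta$ in Theorem~\ref{second} gives $(1+\delta)/(2+\delta)$ in Theorem~\ref{main}. So the Weyl bound would follow from the Lindel\"of hypothesis on average for this second moment.
\end{remark}

\begin{remark}
Sections~\ref{s3} and \ref{s4} adapt known ideas. These are the positive first moment of Conrey--Iwaniec \cite{CI} and Li \cite{Li}, the family and character sum of Petrow--Young \cite{PY}, the enlargement of the family as in \cite{LNQ,GHLN}, and the period identity of Kwan \cite{Kw} and Wu \cite{Wu}. The new argument is in Sections~\ref{s5}--\ref{s7}. We bound the second moment by the mass of a cusp form on a closed horosphere, choose the form to have an unusually large stabilizer at $q$, and count the returns of the thickened horosphere. Thickening an orbit by the stabilizer of a test vector is familiar from \cite{BR,BJN,Ne}, and averaging along a unipotent subgroup from \cite{Ve}.
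\end{remark}

\section{Preliminaries}\label{s2}

Implied constants may depend on $\pi$, $q$ and $\eps$, and we assume that $M$ and $Q$ are large. Let $\e$ be the standard character of $\A/\Q$, with $\e(x)=e^{2\pi ix}$ on $\R$. We use the same letter for its local components. Additive measures are self-dual, and $d^\times x=dx/|x|$ locally. Let $G=PGL_3$, let $u_{ij}(x)$ be the elementary matrices, and let $N$ be the group of all
$$
n(x,y,z)=u_{12}(x)u_{23}(y)u_{13}(z).
$$
We place $GL_2$, with its upper unipotent subgroup $N_2$, in the upper left corner. A superscript $(q)$ on an $L$-function removes the Euler factor at $q$.

Write $L(s,\pi)=\sum\lambda(m)m^{-s}$. Each $\varphi\in\pi$ below has Whittaker function $W=\prod_vW_v$, with $W_p$ spherical and $W_p(1)=1$ for $p\ne q$. Thus $\prod_{p\neq q}W_p(\diag(m,1,1))=\lambda(m)/m$ for positive integers $m$ prime to $q$. We have
\begin{equation}\label{fourier}
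\varphi(g)=\sum_{\gamma}W(\diag(\gamma,1)g)=\sum_\gamma W(\diag(1,\gamma)g),
\end{equation}
where $\gamma$ runs over $N_2(\Q)\backslash GL_2(\Q)$. Moreover $\|\varphi\|\asymp\|W_\infty\|\|W_q\|$, where $\|W_v\|^2=\int_{N_2\backslash GL_2}|W_v|^2$. The function $W_v$ is determined by its restriction to $GL_2$. Every smooth $(N_2,\e)$-equivariant function with compact support modulo $N_2$ is such a restriction, and $W_\infty$ depends continuously on it \cite{GK,Ja}.

For a character $\eta$ of $\Q_q^\times$, the local functional equation \cite{JPSS} is
\begin{multline}\label{lfe}
\int W_q\left(\begin{smallmatrix}0&m&0\\0&0&m\\1&0&0\end{smallmatrix}\right)\eta^{-1}(m)|m|^{-s}d^\times m\\
=\gamma(s,\pi_q\otimes\eta)\iint W_q\left(\begin{smallmatrix}a&0&0\\x&1&0\\0&0&1\end{smallmatrix}\right)\eta(a)|a|^{s-1}dx\,d^\times a.
\end{multline}

Put $\hgt(g)=\max|\det g|\,\|\mathbf ug\|^{-3}$, where $\mathbf u$ runs over the nonzero rows in $\Q^3$ and $\|\cdot\|$ is the product of the standard local norms.

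\begin{lemma}\label{mass}
Suppose that $W_q$ is fixed by a principal congruence subgroup of level $Q^{O(1)}$. Then for $V>0$
$$
\int_{\substack{G(\Q)\backslash G(\A)\\ \hgt(g)\geq1/V}}|\varphi(g)|^2dg\ll Q^\eps V\|W_q\|^2,
$$
with a constant controlled by a Sobolev norm of $W_\infty$. The same holds with $\hgt({}^tg^{-1})$ in place of $\hgt(g)$.
\end{lemma}

\begin{proof}
We may assume $V\leq1$. The indicator function of the domain is at most $V\sum_{\mathbf u\in\mathbb P^2(\Q)}(|\det g|\,\|\mathbf ug\|^{-3})^{1+\eps}$. Unfolding this Eisenstein series against $|\varphi|^2$ gives a convergent Rankin--Selberg Euler product, multiplied by
$$
\int_{K_v}\int_{N_2\backslash GL_2}|W_v(gk)|^2|\det g|^\eps dg\,dk\qquad(v=q,\infty),
$$
where $K_v$ is the standard maximal compact subgroup. At $q$ the invariance of $W_q$ forces $|\det g|\leq Q^{O(1)}$ on the support. This proves the first claim. For the second, use the contragredient.
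\end{proof}

\section{Positivity and reciprocity}\label{s3}

In this section and the next, $\pi=\Sym f$. It is cuspidal \cite{GJ}, self-dual, and tempered at infinity. Let $M=q^\ell$, and let $U$ be a power of $q$ with
$$
q\leq U\leq(M/q)^{1/2},
$$
to be chosen at the end. We regard Dirichlet characters of $q$-power modulus as characters of $\Q_q^\times$ that are trivial at $q$. There is $t_\chi\in\Q_q$ with $|t_\chi|=M$ such that $\chi(1+x)=\e(t_\chi x)$ for $|x|\leq M^{-1/2}$.

Let $K_0\subset PGL_2(\Q_q)$ be the image of the matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in GL_2(\Z_q)$ with $M\mid c$ and $a\equiv d\bmod U$. Put $\kappa=1/\vol K_0\asymp MU$, and let $\Phi_q$ be $\kappa\chi(a/d)$ on $K_0$ and zero elsewhere. Fix a nonnegative bump function $\Phi^0_\infty$ with small support around the identity of $PGL_2(\R)$, and put $\Phi_\infty(g)=\int\Phi_\infty^0(gg')\Phi^0_\infty(g')dg'$. Define $\varphi$ by
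$$
W_v(g)=\omega_v(\det g)\int\Phi_v(u_{12}(x)g)\e(-x)dx\qquad(g\in GL_2(\Q_v),\ v=q,\infty).
$$
Here $\omega_q$ is the indicator function of $\Z_q^\times$, and $\omega_\infty\geq0$ is a fixed bump function on $(0,\infty)$. Set
$$
I(z)=\int_0^1\varphi(u_{12}(x)\diag(z,z,1))\e(-x)dx,\qquad\mathcal M=\int_0^\infty I(z)d^\times z.
$$
The last integral converges absolutely since $\varphi$ is cuspidal.

\begin{lemma}\label{positive}
We have $\mathcal M\geq0$ and $|L(\frac12,\pi\otimes\chi)|^2\ll M^\eps(1+\mathcal M)$.
\end{lemma}

\begin{proof}
Up to a positive constant, $\mathcal M$ is the Whittaker coefficient at the identity of the rapidly decreasing function $g\mapsto\int_{\A^\times/\Q^\times}\varphi(\diag(zg,1))d^\times z$ on $PGL_2(\Q)\backslash PGL_2(\A)$. Expand this function spectrally and unfold the resulting Rankin--Selberg integrals. Only generic $\sigma$ unramified at the primes $p\neq q$ occur. Since $\Phi_q$ is a self-adjoint idempotent, such a $\sigma$ contributes a positive constant times
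\begin{equation}\label{spec}
L^{(q)}(\tfrac12,\pi\times\sigma)\sum_\phi\left|\int_{PGL_2(\R\times\Q_q)}\overline{\Phi_\infty^0\Phi_q(g)}\,W_\phi(g)dg\right|^2.
\end{equation}
Here $\phi$ runs over an orthonormal basis of the vectors that are spherical at all $p\ne q$. For cuspidal $\sigma$ the $L$-value is nonnegative by Lapid's theorem \cite{La}, because $\pi$ is orthogonal, $\sigma$ is symplectic, and the omitted local factors are positive. For Eisenstein $\sigma$ it is the square of an absolute value.

We keep only the Eisenstein series attached to $\chi|\cdot|^{it}$ and its inverse, with $|t|\leq t_0$ for a small fixed $t_0$. A twist of $\sigma_q$ has conductor $M$ and a unitary unramified inducing character. Twisting its newvector back gives a vector on which $K_0$ acts by $\chi(a/d)$, and whose Kirillov function has absolute value $|y|^{1/2}\mathbf 1_{\Z_q}(y)$. At infinity take a flat section whose Whittaker function is nonzero at the identity for $t=0$. By the usual formula for the norm of an Eisenstein series in the Whittaker model \cite[\S2.2]{MV}, the sum in \eqref{spec} is $\gg|L(1+2it,\chi^2)|^{-2}\gg M^{-\eps}$. Hence
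$$
\int_{-t_0}^{t_0}|L(\tfrac12+it,\pi\otimes\chi)|^2dt\ll M^\eps\mathcal M.
$$
The $L$-function is $M^{O(1)}$ in the disc $|t|\leq2t_0$. So on $[-t_0,t_0]$ it differs by at most $1$ from a Taylor polynomial of degree $O(\log M)$. Nikolskii's inequality for this polynomial completes the proof.
\end{proof}

Put $\mathcal W_v(m,b)=W_v(\diag(m,m,1)u_{32}(b))$. The second expansion in \eqref{fourier} gives
\begin{equation}\label{kwan}
I(z)=\sum_{m\in\Q^\times}\sum_{b\in\Q}\mathcal W_\infty(mz,bz)\prod_p\mathcal W_p(m,b).
\end{equation}
For $p\neq q$ the Iwasawa decomposition shows that $\mathcal W_p(m,b)=\mathbf 1_{\Z_p}(b)\mathcal W_p(m,0)$. Also $\mathcal W_q(m,0)=\kappa\mathbf 1_{\Z_q^\times}(m)$.

\begin{lemma}\label{dual}
Let $|b|=1/C$. Then $\mathcal W_q(m,b)=0$ unless $C\geq MU$ and $|m|=1$. In that case
$$
\mathcal W_q(m,b)=c_0UC^2\iint\limits_{|v_1|=|v_2|=M/C}\chi\left(\frac{v_2(1+v_1)}{v_1(1+v_2)}\right)\e\left(-\frac mb(v_1+v_2+v_1v_2)\right)dv_1dv_2,
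$$
where $c_0\ll1$ depends on neither $m$ nor the unit part of $b$.
\end{lemma}

\begin{proof}
Consider
$$
\mathcal O(y)=\iint\Phi_q\begin{pmatrix}x_1&x_1x_2+y\\1&x_2\end{pmatrix}\e(-x_1-x_2)dx_1dx_2.
$$
This vanishes unless $|y|=C^2$ for a power $C\geq M$ of $q$. Integrating out $x_2$ then gives
$$
\mathcal O(y)=\kappa\int_{|x_1|=C,\ |x_1-x_2|\leq C/U}\chi(x_1/x_2)\e(-x_1-x_2)dx_1,\qquad x_2=-y/x_1.
$$
Replacing $x_1$ by $x_1(1+s)$ and averaging over $|s|\leq C^{-1/2}$, we may restrict to $|x_1-x_2-2t_\chi|\leq(qC)^{1/2}$. On this set $|x_1-x_2|\leq C/U$ holds if and only if $C\geq MU$. So $\mathcal O(y)=0$ for $C<MU$, while for $C\geq MU$ the condition on $x_1-x_2$ can be dropped.

Let $W'$ be the right translate of $W_q$ by $\diag\left(\left(\begin{smallmatrix}0&-b^2\\-b&0\end{smallmatrix}\right),1\right)u_{23}(1/b)$. Multiplying out the matrices, we find
\begin{align*}
\mathcal W_q(m,b)&=\e(m/b)\,W'\left(\begin{smallmatrix}0&m&0\\0&0&m\\1&0&0\end{smallmatrix}\right),\\
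\int W'\left(\begin{smallmatrix}a&0&0\\x&1&0\\0&0&1\end{smallmatrix}\right)dx&=|b|^{-1}\omega_q(ab^3)\mathcal O(ab).
\end{align*}
Write $\mathcal W_q(m,b)=\e(m/b)\mathcal H(m/b)$. By \eqref{lfe}, $\mathcal H=0$ unless $C=1/|b|\geq MU$, and then
$$
\int\mathcal H(x)\eta^{-1}(x)|x|^{-s}d^\times x=\frac\kappa C\,\eta(-1)\gamma(s,\pi_q\otimes\eta)\prod_\pm\int f_\pm(x)\eta(x)|x|^sd^\times x,
$$
where $f_\pm(x)=\chi^{\pm1}(x)\e(-x)\mathbf 1_{|x|=C}$. Since $C>M$, the right side vanishes unless $\eta$ has conductor $C$. For such $\eta$ we have
$$
\gamma(s,\pi_q\otimes\eta)=\gamma(s,\eta)^3,\qquad\gamma(s,\eta)=\int_{|x|=C}\e(x)\eta^{-1}(x)|x|^{1-s}d^\times x.
$$
Absorb two of the three factors by Tate's functional equation, with $\hat f(u)=\int f(x)\e(xu)dx$. Mellin inversion gives
$$
\mathcal H(x)=\kappa\,\mathbf 1_{|x|=C}\iint\hat f_+(u_1)\hat f_-(u_2)\e\left(-\frac x{u_1u_2}\right)du_1du_2.
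$$
Here $\hat f_\pm(u)$ is supported on $|u-1|=M/C$, where it equals $CM^{-1/2}\chi^{\mp1}(u-1)$ up to a constant of modulus one. Now substitute $u_i=1/(1+v_i)$.
\end{proof}

\section{The character sum $G_C(\psi)$}\label{s4}

For $m\in\Z_q^\times$ and a power $C\geq MU$ of $q$, expand
$$
\mathcal W_q(m,C)=C^{1/2}\sum_\psi G_C(\psi)\psi(m)
$$
in the characters of $\Z_q^\times$.

\begin{lemma}\label{charsum}
Let $\psi$ have conductor $Q$. If $Q\leq q$, then $G_C(\psi)\ll UMC^{-1/2}$. If $Q\geq q^2$, then $G_C(\psi)=0$ unless $C=M^2/Q$, and in that case $G_C(\psi)\ll U$.
\end{lemma}

\begin{proof}
In Lemma~\ref{dual} put $v=v_1$ and $v_1+v_2+v_1v_2=-rv$. If $Q\leq q$, the integral over $m$ restricts us to $|rv|\leq q/C$, and a trivial estimate suffices. For $Q\geq q^2$ that integral is a Gauss sum, and we get
$$
G_C(\psi)\ll UM\sqrt{Q/C}\,\left|\iint\chi\left(\frac{(1+v)(1+r)}{1-rv}\right)\psi(rv)\,d^\times v\,d^\times r\right|.
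$$
The domain is $|v|=M/C$, $|r|=Q/M$, $|1+r|=1$. Let $Q_1=\max(Q,M^2/C)$, and define $t_\psi$ in the same way as $t_\chi$. Multiplying $v$ and $r$ by $1+s_1$ and $1+s_2$, with $|s_i|\leq Q_1^{-1/2}$, multiplies the integrand by $\e(s_1\Theta_1+s_2\Theta_2)$, where
$$
\Theta_1=t_\psi+\frac{t_\chi v(1+r)}{(1+v)(1-rv)},\qquad\Theta_2=t_\psi+\frac{t_\chi r(1+v)}{(1+r)(1-rv)}.
$$
So we may restrict to $|\Theta_i|\leq(qQ_1)^{1/2}<Q_1$. The two terms of $\Theta_1$ have sizes $Q$ and $M^2/C$, which must therefore agree. Then $|v|=|r|<1$, and $(v,r)\mapsto(\Theta_1,\Theta_2)/t_\chi$ is an isometry. The remaining set thus has measure $O(1/Q)$.
\end{proof}

\begin{lemma}\label{recip}
For every fixed $B$ we have
\begin{multline*}
M^{-\eps}|L(\tfrac12,\pi\otimes\chi)|^2\ll MU\\
+U\sum_{q^2\mid Q\mid M/U}\int_\R\ \sideset{}{^\star}\sum_{\psi\bmod Q}\left|L(\tfrac12+it,\pi\otimes\psi)L(\tfrac12-it,\bar\psi)\right|\frac{dt}{(1+|t|)^B}.
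\end{multline*}
\end{lemma}

\begin{proof}
The Iwasawa decomposition and the standard bounds for tempered Whittaker functions give $\mathcal W_\infty(m,b)\ll|m|^{1-\eps}(1+|m|+|b|)^{-B}$ for all $B$. The same holds after applying $m\partial_m$ and $b\partial_b$ repeatedly. So the Mellin transforms $\widetilde{\mathcal W}(s_1,s_2)$ of the four functions $\mathcal W_\infty(\pm m,\pm b)/m$ are holomorphic for $\mathrm{Re}\,s_i>0$ and decay rapidly in vertical strips.

The terms of \eqref{kwan} with $b=0$ give $\kappa$ times a fixed function of $z$. This function is integrable because $L(s,\pi)$ is entire, so these terms contribute $O(MU)$ to $\mathcal M$. The terms with $m,b>0$ give
$$
\int_{(2)}\int_{(2)}\frac{\widetilde{\mathcal W}(s_1,s_2)}{z^{s_1+s_2-1}}\sum_{C\geq MU}\sum_\psi\frac{G_C(\psi)}{C^{s_2-1/2}}L^{(q)}(s_1,\pi\otimes\psi)L^{(q)}(s_2,\bar\psi)\frac{ds_1ds_2}{(2\pi i)^2},
$$
and the other signs give the same expression with a factor $\psi(\pm1)$. Move both contours to real part $1/2$. The shifted integral is a Schwartz function of $\log z$, and integrating it over $z$ imposes $s_1+s_2=1$. By Lemma~\ref{charsum} the result is bounded by the right side of the lemma.

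The residues at $s_2=1$ add up to $\sum_CG_C(1)C^{-1/2}\ll U$ times a function of $z$ independent of $\chi$ and $U$. Their sum is integrable, because $I(z)$ and all the other terms are, so it contributes $O(U)$. Now apply Lemma~\ref{positive}.
\end{proof}

\section{A test vector and a Poincar\'e series}\label{s5}

From now on $\pi$ is as in Theorem~\ref{second}. Let $Z$ be the least power of $q$ with $Z^4\geq Q$. Then $Z^3\mid Q$. We shall prove that
\begin{equation}\label{goal}
\sideset{}{^\star}\sum_{\psi\bmod Q}\Bigl|\sum_m\lambda(m)\psi(m)h(m/X)\Bigr|^2\ll XQ^{\frac54+\eps}\qquad(X\leq QZ^3)
\end{equation}
for smooth $h$ supported in $[1,2]$, with polynomial dependence on finitely many derivatives of $h$. By the approximate functional equation \cite[Theorem 5.3]{IK}, this gives Theorem~\ref{second} for $|t|\leq Q^{1/100}$. For larger $|t|$ the convexity bound suffices. If $X\leq QZ$, then \eqref{goal} follows from orthogonality and the Rankin--Selberg bound. So we write
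$$
X=QH,\qquad H=Z^2/E,\qquad Z^{-1}\leq E\leq Z.
$$

To $g\in GL_3(\Q_q)$ attach the blocks
$$
\mathbf a=\begin{pmatrix}g_{11}&Z^3g_{13}\\Z^{-3}g_{31}&g_{33}\end{pmatrix},\quad\mathbf b=\begin{pmatrix}Zg_{12}\\Z^{-2}g_{32}\end{pmatrix},\quad\mathbf c=(Z^{-2}g_{21},Zg_{23}),\quad d=g_{22}.
$$
The blocks of $gg'$ are $\mathbf{aa}'+Z\mathbf{bc}'$, $\mathbf{ab}'+\mathbf bd'$, $\mathbf{ca}'+d\mathbf c'$ and $dd'+Z\mathbf{cb}'$. Let $J_0$ be the group on which all blocks are integral, $d$ is a unit, and $\mathbf a$ is invertible and upper triangular modulo $q$. Its volume is $\asymp Z^{-2}$. On the subgroup $\det\mathbf a\equiv d^2\bmod Z$ define
$$
\partial(g)=d^{-1}\mathbf c-d^{-2}(\mathbf b_2,-\mathbf b_1)\mathbf a\bmod Z.
$$
The product rule gives $\partial(gg')=\partial(g)\mathbf a'/d'+\partial(g')$. Hence
$$
J=\{g:\partial(g)=0\},\qquad J^+=\{g:\partial(g)\in(0,Z/q)\Z_q\}=u_{23}(q^{-1}\Z_q)J
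$$
are groups, and $\vol J\asymp Z^{-5}$. We have
$$
J\cap N=\{n(x,y,z):x\in Z^{-1}\Z_q,\ x+y\in\Z_q,\ z\in Z^{-3}\Z_q\},
$$
which has volume $Z^4$. Right multiplication by $J\cap N$ can clear the entries $g_{12}$ and $g_{13}$ of any $g\in J$. After that $g_{23}$ is integral and can be cleared too. So every element of $J$ is a product, in either order, of an element of $J\cap N$ and a lower triangular element of $J$.

\begin{lemma}\label{vector}
There is a $J$-invariant $W_q$, with mean zero under right translation by $u_{23}(q^{-1}\Z_q)$, such that $\|W_q\|^2\asymp Z^{-4}$ and
$$
W_q(\diag(y_1y_2,y_2,1))=\begin{cases}1&\text{if $y_2\in\Z_q^\times$ and $y_1\equiv y_2\bmod Z$,}\\0&\text{otherwise.}\end{cases}
$$
\end{lemma}

\begin{proof}
The representation $\pi_q$ is induced from an unramified character of the Borel subgroup $\mathcal B$. It therefore contains a $J$-invariant function supported on $\mathcal Bw_0J=\mathcal Bw_0(J\cap N)$, where $w_0$ is the long Weyl element. Its Jacquet integral at $\diag(y_1y_2,y_2,1)$ is an unramified character times $\int_{J\cap N}\e(-y_1x-y_2y)dn$. Divide by $Z^4$ and subtract the average over $J^+$. This gives the stated values.

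Invariance under $u_{13}(Z^{-3}\Z_q)$ and $u_{23}(\Z_q)$, together with the mean zero property, shows that $W_q|_{GL_2}$ is supported on matrices with bottom row in $Z^3\Z_q\times\Z_q^\times$. Since $u_{21}(Z^3\Z_q)\subset J$, its absolute value is the indicator function of a set of measure $\asymp Z^{-1}Z^{-3}$.
\end{proof}

Take this $W_q$, and choose $W_\infty$ with $W_\infty\left(\begin{smallmatrix}0&-s\\1&t\end{smallmatrix}\right)=sh(s)h_0(t)$, where $h_0$ is a fixed bump function with $\|h_0\|_2=1$. Let $a=\diag(1/Q,1/H,1)\in G(\R)$, and let $d_\rho=\diag(\rho,1,1)\in G(\Q_q)$, where $\rho$ runs over representatives of $(\Z/Z\Z)^\times$. For the corresponding cusp form $\varphi$ put
$$
\varphi_Q(g)=\int_0^1\varphi(u_{13}(z)g)\e(-Qz)dz,\qquad\mathcal I=\sum_\rho\int_{[N]}|\varphi_Q(nad_\rho)|^2dn,
$$
where $[N]=N(\Q)\backslash N(\A)$. We identify $[N]/N(\hat\Z)$ with $N(\Z)\backslash N(\R)$.

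\begin{lemma}\label{reduce}
The left side of \eqref{goal} is at most $XQ^2\mathcal I$.
\end{lemma}

\begin{proof}
Let $b$ be an integer prime to $q$, and let $\gamma_b=\left(\begin{smallmatrix}\bar b&*\\Q&b\end{smallmatrix}\right)\in SL_2(\Z)$. By \eqref{fourier}, the coefficient of $\e(by)$ in $\varphi_Q(u_{23}(y)u_{12}(x)ad_\rho)$ is
$$
\sum_{m\in\Q^\times}W(\diag(m,1,1)\gamma_bu_{12}(x)ad_\rho).
$$
The factor at $q$ reduces to $W_q(\diag(m\rho/b,b,1))$. The factor at infinity is $\e(m\bar b/Q)(m/X)h(m/X)h_0((b+Qx)/H)$. So the coefficient equals
$$
\frac1Xh_0\left(\frac{b+Qx}H\right)S_\rho(b),\qquad S_\rho(b)=\sum_{m\rho\equiv b^3\bmod Z}\lambda(m)\e\left(\frac{m\bar b}Q\right)h\left(\frac mX\right).
$$
Bessel's inequality in $y$ and integration over $x$ give $\sum_\rho\sum_b|S_\rho(b)|^2\leq XQ^2\mathcal I$, with $b$ running over $(\Z/Q\Z)^\times$. The functions $S_\rho$ are mutually orthogonal, as one sees by shifting $\bar b$ by multiples of $Q/Z$. So the same bound holds for $\sum_b|\sum_\rho S_\rho(b)|^2$. Gauss sums convert this into the assertion.
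\end{proof}

It remains to prove that $\mathcal I\ll Z^{-3}Q^\eps$. Call $\theta=(\theta_\rho)$ \emph{admissible} if $\theta_\rho(n)$ is $\varphi_Q(nad_\rho)$ times the indicator function of a set that is right invariant under $N(\hat\Z)$, the centre of $N(\A)$, and $N\cap d_\rho J^+d_\rho^{-1}$. Then
$$
\|\theta\|^2:=\sum_\rho\int_{[N]}|\theta_\rho|^2=\sum_\rho\int_{[N]}\varphi(nad_\rho)\overline{\theta_\rho(n)}dn.
$$
A parametrix for a high power $\mathcal D$ of an invariant elliptic operator on $G(\R)$ gives $\varphi=R(f_1)\varphi_1+R(f_2)\varphi_2$, where $R$ is right convolution, $\varphi_1=\mathcal D\varphi$ and $\varphi_2=\varphi$. The real components of the $f_i$ are fixed, have arbitrarily small support around the identity, and have as many derivatives as we wish. The finite components are $\mathbf 1_J/\vol J$ at $q$ and $\mathbf 1_{K_p}$ elsewhere. Thus
\begin{equation}\label{pairing}
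\|\theta\|^2=\sum_{i=1,2}\langle\varphi_i,P_i\rangle,\quad P_i(g)=\sum_\rho\int_{[N]}\theta_\rho(n)\sum_{\gamma\in G(\Q)}\overline{f_i((nad_\rho)^{-1}\gamma g)}dn.
\end{equation}
For either $P=P_i$, unfolding gives
\begin{equation}\label{norm}
\|P\|^2=\sum_{\rho_1,\rho_2}\iint_{[N]^2}\overline{\theta_{\rho_1}(n_1)}\theta_{\rho_2}(n_2)\sum_\gamma F\left((n_1ad_{\rho_1})^{-1}\gamma n_2ad_{\rho_2}\right)dn_1dn_2.
\end{equation}
Here $F=f_i*f_i^*$ has the same properties as $f_i$, and $F(g^{-1})=\overline{F(g)}$. Every $\gamma$ that contributes can be scaled to have determinant $1$.

For any matrix $g$, write its bottom row as $(A_1,B_1,C_1)$ and the first column of $g^{-1}$ as ${}^t(C_2,B_2,A_2)$. We call these the coordinates of $g$. Together with $\det g$ they determine the coset $Ng$, and they satisfy
\begin{equation}\label{pluck}
A_1C_2+B_1B_2+C_1A_2=0.
\end{equation}
A lower triangular $g\in J_0$ lies in $J$ exactly when
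\begin{equation}\label{inJ}
g_{22}^2\equiv C_1/C_2\bmod Z,\qquad\Delta(g):=B_1C_2+B_2C_1\equiv0\bmod Z^3.
\end{equation}
So on the support of \eqref{norm} the $q$-adic coordinates of $\gamma n_2$ have the form $A_i=Z^3k_i$, $B_i=Z^2b_i$, with $k_i\in\Z$, $b_i\in\Z_q$, $C_i\in\Z_q^\times$ and
\begin{equation}\label{cong}
k_1C_2+k_2C_1+Zb_1b_2=0,\qquad b_1C_2+\rho_2b_2C_1\equiv0\bmod Z.
\end{equation}
The small support at infinity gives $|k_i|<Q/Z^3\leq Z$. Hence either $k_1=k_2=0$, or
$$
k_i=q^j\kappa_i,\qquad q\nmid\kappa_1\kappa_2,\qquad Z^3q^j\mid Q,\qquad q^j<Z.
$$

\begin{lemma}\label{degenerate}
The terms with $k_1=k_2=0$ contribute $O(Z\|\theta\|^2)$ to \eqref{norm}.
\end{lemma}

\begin{proof}
By symmetry we may replace $|\theta_{\rho_1}(n_1)\theta_{\rho_2}(n_2)|$ by $|\theta_{\rho_2}(n_2)|^2$, and we may take $n_2$ real. By \eqref{cong} the integers $b_1,b_2$ are divisible by $Z$. The support at infinity gives $b_1\ll1/E$ and $b_2\ll E$, and then confines the integers $C_1,C_2$ to intervals of bounded length. So $O(1)$ cosets $N(\Q)\gamma$ occur. Each determines $\rho_1$, and the unfolded integral over $n_1$ is $\ll Q^{-2}\vol(J\cap N)/\vol J\ll Z$.
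\end{proof}

\section{The local integrals $T_v$}\label{s6}

The remaining $\gamma$ lie in $N(\Q)wN(\Q)$, where
$$
w=\begin{pmatrix}0&0&1/A_2\\0&-A_2/A_1&0\\A_1&0&0\end{pmatrix}.
$$
For fixed $w$, both integrals in \eqref{norm} unfold to $N(\A)$, and we obtain a tensor product of local forms. For $v\neq q$ these are
$$
T_v(\xi,\xi')=\iint_{N(\Q_v)^2}\overline{\xi(n_1)}\xi'(n_2)F_v(n_1^{-1}wn_2)dn_1dn_2.
$$
They are defined on functions with $\xi(n(x,y,z))=\e(\varkappa z)\xi(x,y)$, where $|\varkappa|=1$, with the norm of $L^2(\Q_v^2)$. To reach this form at infinity we conjugate by $a$. That replaces $A_i$ by $A_i/Q$ and produces a factor $Q^{-3}$ in the operator norm. With this convention, $\mathsf A=\max(|A_1|_v,|A_2|_v)\leq1$ for all $v\neq q$.

\begin{lemma}\label{local}
For $p\neq q$ we have $\|T_p\|\leq\mathsf A^{-1}$, and $\|T_p\|\ll\mathsf A^{-3/4}$ with an absolute constant. If $|A_1|=|A_2|$, the restriction of $T_p$ to functions supported on $\Z_p^2$ has norm $\ll\mathsf A^{-1/2}$. At infinity, $\|T_\infty\|\ll Q^\eps\mathsf A^{-3/4}$.
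\end{lemma}

\begin{proof}
The coordinates of $wn(x,y,z)$ are $A_1,A_2$ and
$$
B_1=A_1x,\quad B_2=-A_2y,\quad C_1=A_1(xy+z),\quad C_2=-A_2z.
$$
They are bounded on the support. At $p$ the support condition is that both triples be primitive, and then $n_2$ determines $n_1$ modulo $N(\Z_p)$. Schur's test gives $\|T_p\|\leq\mathsf A^{-1}$, and likewise $\|T_\infty\|\ll\mathsf A^{-1}$. So we may assume $\mathsf A<1$ at $p$, and $\mathsf A<Q^{-7\eps}$ at infinity.

Put $u=A_1/A_2$. When $C_1C_2\neq0$ we have
$$
wn(x,y,z)=n(x^*,y^*,z^*)\begin{pmatrix}1/C_2&0&0\\-B_2/C_1&C_2/C_1&0\\A_1&B_1&C_1\end{pmatrix},
$$
with $x^*=-ux/C_2$, $y^*=-y/(uC_1)$ and $z^*=-1/(A_1C_2)$.

At $p$ we may take $\xi,\xi'$ to be right $N(\Z_p)$-invariant. If both are supported on $\Z_p^2$, we may put $x=y=0$. The $z$-integral is then a Kloosterman sum modulo $\mathsf A^{-1}$ with unit arguments, and Weil's bound gives the third claim.

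For the exponent $3/4$ we first reduce to the form
\begin{equation}\label{model}
\iiint\overline{\xi(x^*,y^*)}\xi'(x,y)\e(\varkappa(z-z^*))dx\,dy\,dz,
\end{equation}
where the supports of $\xi,\xi'$ fix the sizes of $x,y,x^*,y^*$ so that $|C_i|\asymp1$. At $p$, both $C_i$ are units on a proportion $1$ or $1-1/p$ of each coset $n_2N(\Z_p)$ in the support. The proportion depends only on $|x|$ and $|y|$. We may therefore restrict to this part and split according to $|x|$ and $|y|$, which determine $|x^*|$ and $|y^*|$.

At infinity the $C_i$ are close to $1$, and $n_1=n(x^*,y^*,z^*)n_0$ with $n_0$ bounded. Fix $n_0$ and absorb it into $\xi$. Make a smooth dyadic partition in $\pm x$ and $\pm y$; the corresponding ranges of $x^*,y^*$ have bounded overlap. The factor $F_\infty$ is a function of $B_1,B_2,C_1,C_2$ with bounded derivatives. Mellin inversion in $C_1=-y/(uy^*)$ and $C_2=-ux/x^*$ absorbs it into $\xi$ and $\xi'$.

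Now put $t=x/y$ and $t^*=x^*/y^*$. By \eqref{pluck},
$$
t^*=-u^3t-uA_1xx^*,\qquad dx\,dy\,dz=\frac{|uC_1C_2|}{|A_2|}\,|yy^*|\,d^\times x\,d^\times x^*dt,
$$
while $\|\xi'\|^2=\iint|y|^2|\xi'|^2d^\times x\,dt$. Apply Plancherel's theorem in $t$, with dual variable $\tau$, and rescale $x,x^*$ to variables $r,s$ of size $1$. It follows that \eqref{model} has norm $\ll|A_1A_2|^{-1/2}\sup_\tau\|\mathsf K_\tau\|$, where $\mathsf K_\tau$ has kernel
$$
\e(\alpha_1s/r+\alpha_2r/s+\alpha_3rs),\qquad|\alpha_1|\asymp|A_1|^{-1},\ |\alpha_2|\asymp|A_2|^{-1},\ |\alpha_3|\asymp|\tau A_2x^2|.
$$
At $p$ these relations are equalities. The kernel of $\mathsf K_\tau\mathsf K_\tau^*$ is
\begin{equation}\label{kk}
\int\e\left((s-s')\left(\frac{\alpha_1}r+\Bigl(\alpha_3-\frac{\alpha_2}{ss'}\Bigr)r\right)\right)d^\times r.
\end{equation}
This is $\ll|\alpha_1(s-s')|^{-1/2}$, by Weil's bound or the second derivative test. Hence $\|\mathsf K_\tau\|\ll|A_1|^{1/4}$. This suffices if $|A_1|=|A_2|$ at $p$, or $|A_1|\asymp|A_2|$ at infinity.

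In the remaining case we use two symmetries before reducing to \eqref{model}. By \eqref{pluck}, one of $|B_1|,|B_2|$ is small, meaning less than $1$ at $p$ and $O(Q^{-3\eps})$ at infinity. The outer automorphism preserving $N$ exchanges the indices $1$ and $2$. So after splitting $\xi'$ in two we may assume that $|B_2|$ is small. Passing to the adjoint exchanges $A_1$ and $A_2$ and keeps $|B_2|$ small. We may thus also assume that $|A_1|>|A_2|$, by a large factor at infinity. Then \eqref{pluck} gives $|xy|\asymp|A_2|^{-1}$, and so $|y|>1$.

At $p$ the function $\xi'$ is $\Z_p$-periodic in $y$, so only $|\tau|\leq|y^2/x|$ occurs. At infinity, translation in $y$ is a right translation. The smoothness of $F_\infty$ therefore lets us mollify $\xi'$ in $y$ at scale $Q^{-\eps}$ at the outset, with negligible error. Then only $|\tau|\leq Q^{2\eps}|y^2/x|$ matters. As $|A_2xy^2|\asymp|B_2/A_2|$, in both cases $\alpha_2$ dominates $\alpha_1$ and $\alpha_3$. So \eqref{kk} is $\ll\min(1,|\alpha_2(s-s')|^{-1})$, and at $p$ it vanishes for $|\alpha_2(s-s')|>p$. This gives $\|\mathsf K_\tau\|\ll|A_2|^{1/2}$, up to a logarithm at infinity, which is more than enough.
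\end{proof}

At $q$ define $\beta$ by $q^\beta=(q^j,b_1)$. By \eqref{cong} we also have $q^\beta=(q^j,b_2)$. Put
\begin{equation}\label{nu}
r_i=\frac{b_i}{\kappa_i},\qquad\nu=\min\left\{\frac{(r_1-\rho_2r_2,Z)}Z,\ q^{\beta-j/2}\right\}.
\end{equation}

\begin{lemma}\label{atq}
Let $g=(n_1d_{\rho_1})^{-1}wn_2d_{\rho_2}\in J$. The part of the $q$-adic integral where $\Delta(g)\not\equiv0\bmod Z^3q^{\beta-1}$ vanishes. The remaining part is stable under $g\mapsto g^{-1}$. On it, for given $b_1,b_2,\rho_2$, the coordinate $C_1$ lies in a set of measure $O(\nu)$.
\end{lemma}

\begin{proof}
In the first two paragraphs the coordinates are those of $g$. Left multiplication by $J\cap N$ does not change $\Delta(g)$. Right multiplication by $n(x,y,z)\in J\cap N$ changes it modulo $Z^3q^\beta$ by
$$
x(A_1C_2+A_2C_1)+z(A_1B_2-A_2B_1)=-xB_1B_2+z(A_1\Delta(g)+B_1^2B_2)/C_1\equiv0.
$$
So we may take $g$ lower triangular. Writing $g^{ik}$ for the entries of $g^{-1}$, we have
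$$
\Delta(g^{-1})=g_{11}g^{32}+g_{21}g^{33}=-\frac{g_{11}}{g_{22}g_{33}}(B_1+g_{22}^2B_2).
$$
By \eqref{inJ} this is a unit multiple of $\Delta(g)$ modulo $Z^3q^\beta$. Since $g$ and $g^{-1}$ have the same $j$ and $\beta$, the symmetry follows.

Suppose that $\Delta(g)\not\equiv0\bmod Z^3q^{\beta-1}$. Let $s$ run over $q^{-1}\Delta(g)^{-1}\Z_q$, which lies in $Z^{-3}q^{1-\beta}\Z_q$, and write $gu_{13}(s)=n(\tilde x,\tilde y,\tilde z)\tilde g$ with $\tilde g$ lower triangular. The coordinates $A_i,B_i$ are unchanged, and by \eqref{pluck} so is $C_1/C_2$ modulo $Z$. Thus $\tilde g\in J$ and $|\Delta(\tilde g)|=|\Delta(g)|$. Moreover $\tilde z\in Q^{-1}\Z_q$, and
$$
\tilde x=\frac{sg_{11}g^{32}}{1-sg_{11}g^{31}}\in Z^{-1}\Z_q,\qquad\tilde y=\frac{sg_{21}g^{33}}{1+sg_{31}g^{33}}.
$$
Using $\sum_ig^{3i}g_{i1}=0$ we get $\tilde x+\tilde y\equiv s\Delta(g^{-1})\bmod\Z_q$. The central character is trivial on $Q^{-1}\Z_q$. So this shift of $n_2$ leaves $\theta_{\rho_2}(n_2)$ fixed, while averaging over $s$ averages $\theta_{\rho_1}$ over $u_{23}(q^{-1}\Z_q)$. The result is zero by Lemma~\ref{vector} and admissibility.

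Finally, eliminating $C_2$ from \eqref{cong}, we find on the remaining part that
$$
\kappa_1\kappa_2(r_1-\rho_2r_2)C_1+Zq^{-j}b_1^2b_2\equiv0
$$
both modulo $Z$ and modulo $Zq^{\beta-1}$. The first congruence gives the first bound in \eqref{nu}. If $j>2\beta+1$, then both $b_i$ have valuation $\beta$, and the second congruence determines $C_1$ modulo $q^{j-2\beta-1}$. So the measure is always $\ll\min(1,q^{2\beta-j})\leq q^{\beta-j/2}$.
\end{proof}

We now combine the places. For integers $k_i=q^j\kappa_i$ and $b_i$, and real $x,y$, put
\begin{gather*}
k=\max|k_i|,\qquad c=(\kappa_1,\kappa_2),\qquad e_i=(\kappa_i,b_i),\qquad D_i=|\kappa_i|/e_i,\\
Y_1=|k_1|/Z+E|Zk_1x+b_1|,\qquad Y_2=|k_2|/Z+|Zk_2y-b_2|/E.
\end{gather*}
Let $e_0$ be the largest divisor of $c$ prime to $D_1D_2$. Define
\begin{equation}\label{mult}
\mathfrak m(x,y,\rho)=1+\sum_{k_1,k_2,b_1,b_2}q^j\nu\min\left\{\frac ck,\ \frac{(c/k)^{3/4}}{(Ze_0)^{1/4}}\right\},
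\end{equation}
where $\nu$ is formed with $\rho_2=\rho$, and the sum is subject to $(q^j,b_1)=(q^j,b_2)$ and
\begin{equation}\label{conditions}
0<|k_i|<Z,\qquad e_i\mid c\mid e_1e_2,\qquad Y_i\ll1,\qquad Y_1Y_2\ll k/Z.
\end{equation}

\begin{lemma}\label{poincare}
For admissible $\theta$ we have
$$
\|P\|^2\ll ZQ^\eps\sum_\rho\int_0^1\int_0^1|\theta_\rho(n(x,y,0))|^2\,\mathfrak m(x,y,\rho)\,dx\,dy.
$$
\end{lemma}

\begin{proof}
Lemma~\ref{degenerate} accounts for the term $1$. Fix $w$. Modulo $\hat\Z$, the finite parts of the first two coordinates of $n_2$ are $b_1/(Zk_1)$ and $-b_2/(Zk_2)$ with integers $b_i$. So $|\theta_\rho(n_2)|$ is the value of $|\theta_\rho|$ at the real point
$$
(x,y)=\left(x_\infty-\frac{b_1}{Zk_1},\ y_\infty+\frac{b_2}{Zk_2}\right).
$$
At infinity, after conjugation by $a$, we have $Y_i\asymp|A_i|+|B_i|$. The support conditions and \eqref{pluck}, at all $v\neq q$, now give \eqref{conditions}.

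Split the integral according to $(e_1,e_2)$. Away from $q$, these are the largest moduli to which $n_1^{-1}wn_2$ lies in the two standard maximal parabolic subgroups. They are therefore unchanged by inversion, and can be read off from either $n_1$ or $n_2$. At a prime $p\mid e_0$, the numbers $e_1,e_2,\kappa_1,\kappa_2$ have the same valuation, so both functions are restricted to $\Z_p^2$. By Lemma~\ref{local}, the product of the norms at $v\neq q$ is
$$
\ll Q^{-3+\eps}\min\left\{cZ/k,\ (cZ/k)^{3/4}e_0^{-1/4}\right\}.
$$
At $q$ we apply Lemma~\ref{atq}, then $2\|\xi\|\|\xi'\|\leq\|\xi\|^2+\|\xi'\|^2$ for the norms in the other variables. The two resulting terms are exchanged by $\gamma\mapsto\gamma^{-1}$. The sum over $\rho_1$, with the $q$-adic integrals over $n_1$ and the central coordinate of $n_2$, is $\ll Z^5\cdot Z^4\cdot Z^3q^j\nu$. Since $Q\asymp Z^4$, the lemma follows.
\end{proof}

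\section{Spacing of fractions and the final bound}\label{s7}

Divide the terms of \eqref{mult} into $O(Q^\eps)$ classes by fixing $j$, $\beta$, $Z'=(r_1-\rho r_2,Z)$, and the dyadic sizes of $e_i$, $D_i$ and $Y_i$ for $i=1,2$. To a class we attach the quantities
$$
V_1=\frac{Z^2Y_1^3}{E^2e_1^3q^{j+2\beta}},\qquad V_2=\frac{E^2Z^2Y_2^3}{e_2^3q^{j+2\beta}},
$$
which are defined up to bounded factors.

\begin{lemma}\label{count}
Each class contributes $\ll Q^\eps(1+V_1^{-1/2}+V_2^{-1/2})$ to $\mathfrak m(x,y,\rho)$.
\end{lemma}

\begin{proof}
The fraction $r_i$ has reduced denominator $D_i$. By \eqref{conditions}, $r_1$ and $r_2$ lie in intervals of lengths $O(1/(Ee_1D_1))$ and $O(E/(e_2D_2))$. Distinct values of $r_i$ are $\gg D_i^{-2}$ apart, and $\gg Z'D_i^{-2}$ apart if they are congruent modulo $Z'$. Put $R_1=D_1/(Ee_1)$ and $R_2=ED_2/e_2$. Choosing first the fraction with the smaller $R_i$, we see that the number of pairs $(r_1,r_2)$ is
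\begin{equation}\label{pairs}
\ll1+(R_1R_2)^{1/2}+(R_1+R_2+R_1R_2)/Z'.
\end{equation}

Fix a pair. All prime factors of $e_i/e_0$ divide $D_1D_2$, so these two quotients take $O(Q^\eps)$ values. Also $c\leq e_1e_2/e_0$. Summing over $e_0$, the total weight of the pair is at most $O(Q^\eps)$ times
\begin{equation}\label{weight}
\min\left\{\frac{Z'}Z\cdot\frac{q^je_1e_2}k,\ \frac{q^{j/2+\beta}}{Z^{1/4}}\left(\frac{e_1e_2}k\right)^{3/4}\right\}.
\end{equation}
For the term $1$ in \eqref{pairs} we use the second entry. Since $Y_1Y_2\ll k/Z$, it is $\ll(V_1V_2)^{-1/4}$.

For the other terms we use the first entry, noting that $q^je_iD_i\ll k<Z$. Thus $(R_1R_2)^{1/2}\ll k/(q^je_1e_2)$, and the terms $(R_1R_2)^{1/2}$ and $R_1R_2/Z'$ contribute $O(1)$. The term $R_2/Z'$ contributes $\ll Ee_1/Z\ll V_1^{-1/2}$, and the term $R_1/Z'$ contributes $\ll e_2/(EZ)\ll V_2^{-1/2}$.
\end{proof}

So $\mathfrak m$ can be large only if some $V_i$ is small. The next lemma shows that the cusp form has little mass near such points.

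\begin{lemma}\label{small}
For $\mu\geq1$, let $\Omega_\mu$ be the image in $G(\Q)\backslash G(\A)$ of all points $n(x,y,z)ad_\rho g'$ with $x,y,z$ real, $\mathfrak m(x,y,\rho)\geq\mu$, $g'_\infty$ in a fixed compact set, $g'_q\in J^+$, and $g'_p\in K_p$ for $p\neq q$. Then
$$
\int_{\Omega_\mu}|\varphi_i|^2\ll Q^\eps\mu^{-1}Z^{-4}\qquad(i=1,2).
$$
\end{lemma}

\begin{proof}
For $\mu\ll Q^\eps$ this follows from Lemma~\ref{vector}. Otherwise Lemma~\ref{count} shows that each point $g$ in question has a nonempty class with $\min(V_1,V_2)\ll Q^\eps/\mu$. Take a term in that class, and consider the integral row $\mathbf u=(0,Zk_2,-b_2)/e_2$. Then
$$
\|\mathbf ug_\infty\|\ll EY_2/e_2,\qquad|\det g|\asymp E/Z^6,\qquad\mathbf ug_q\in\Z_q^3g_0,
$$
where $g_0=\diag(Z^3q^\beta,Zq^j,q^\beta)\in GL_3(\Q_q)$. Hence $\hgt(gg_0^{-1})\gg1/V_2$.

Similarly, for $\mathbf u=(-b_1,Zk_1,0)/e_1$ we have $\|\mathbf u\,{}^tg_\infty^{-1}\|\ll Z^4Y_1/(Ee_1)$ and $\mathbf u\,{}^tg_q^{-1}\in\Z_q^3g_1$, where $g_1=\diag(q^\beta,Zq^j,Z^3q^\beta)$. Hence $\hgt({}^tg^{-1}g_1^{-1})\gg1/V_1$.

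The matrices $g_0,g_1$ depend only on the class. Apply Lemma~\ref{mass} to the corresponding right translates of $\varphi_i$, and sum over the classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
View $\mathfrak m$ as a function of $(n,\rho)$ with $n\in[N]$. Let $\mathfrak m^*$ be its maximum over right translates by $N\cap d_\rho J^+d_\rho^{-1}$. Then $1\leq\mathfrak m^*\ll Q^{O(1)}$. For dyadic $\mu$, let $\theta_\rho(n)$ be the restriction of $\varphi_Q(nad_\rho)$ to the set $\mu\leq\mathfrak m^*<2\mu$. This $\theta$ is admissible, and the series $P_i$ are supported in $\Omega_\mu$. By \eqref{pairing}, Cauchy's inequality, and Lemmas~\ref{poincare} and \ref{small},
$$
\|\theta\|^2\ll Q^\eps(\mu^{-1}Z^{-4})^{1/2}(Z\mu)^{1/2}\|\theta\|.
$$
Summing over $\mu$ gives $\mathcal I\ll Z^{-3}Q^\eps$. The dependence on $h$ enters only through a Sobolev norm of $W_\infty$. Lemma~\ref{reduce} now yields \eqref{goal}.
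\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Cauchy's inequality in Lemma~\ref{recip}. Use Theorem~\ref{second} for one factor, and the classical bound $\sum^\star_{\psi\bmod Q}|L(\frac12+it,\psi)|^2\ll(Q(1+|t|))^{1+\eps}$ for the other. We obtain
$$
|L(\tfrac12,\Sym f\otimes\chi)|^2\ll M^\eps\left(MU+U(M/U)^{9/8}\right).
$$
With $U=q^{\lceil\ell/9\rceil}$, the right side is $O(M^{10/9+\eps})$.
\end{proof}

\end{document}
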